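\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Fil{Fil}
\DeclareMathOperator\WD{WD}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\ob{ob}
\renewcommand{\phi}{\varphi}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Bfrak}{\mathfrak{B}}
\newcommand{\Vfrak}{\mathfrak{V}}
\newcommand{\Xfrak}{\mathfrak{X}}
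\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Abb}{\mathbb{A}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\begin{document}

\title[Automorphic families beyond finite slope]{Families of automorphic representations beyond finite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $p$-adic analytic families of varying weight through conjugate self-dual automorphic representations of $\GL_n$ that are toral supercuspidal at $p$, and we prove that every member of dominant integral weight is automorphic. The families have the dimension of an eigenvariety, although their local Galois representations are not trianguline. No hypothesis is made on the residual representation. The local ingredient is an analogue of the finite slope space for a non-split torus. In particular, non-CM newforms that are supercuspidal of positive depth at an odd prime vary analytically with the weight.
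\end{abstract}
\maketitle

\section{Introduction}

Finite slope spaces go back to Kisin \cite{Kis1}, who located the eigencurve inside a Galois deformation space by a condition at $p$. Hellmann \cite{Hel} recast this condition in terms of families of trianguline $(\phi,\Gamma)$-modules of any rank, and conjectured that eigenvarieties of definite unitary groups are unions of components of the resulting spaces. This picture is now largely established. The representations on eigenvarieties are trianguline \cite{KPX,Liu}, the local space has become the trianguline variety of \cite{BHS1}, and the comparison near non-critical classical points follows from the vanishing of adjoint Selmer groups \cite{All,NT1,Tho}.

An automorphic representation that is supercuspidal at $p$ has no refinement, and this theory does not deform its weight, apart from twisting. Such representations are Zariski dense in big Hecke algebras \cite{EP}, and the approximation of forms of infinite slope was already studied by Coleman and Stein \cite{CS}. The evident families of infinite slope come from twisting and from automorphic induction. For $\GL_2$ over $\Q$, Conti \cite{Con} introduced a notion of family for which he showed that there are no others; his proof goes through potentially trianguline deformations.

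In this article we show that a large class of supercuspidal representations, in every rank, does vary in analytic families of full dimension. The main theorem is that all members of dominant weight in these families are automorphic.

Let $K$ be an extension of $\Q_p$ of degree $d$, with Galois group $G_K$ and wild inertia group $P_K$, and let $L$ be a large finite extension of $\Q_p$. We call an $n$-dimensional $L$-representation $V$ of $G_K$ \emph{toral} if it is de Rham with regular Hodge--Tate weights and if the restriction of its Weil--Deligne representation $\WD(V)$ to $P_K$ is a sum of $n$ distinct characters. The set $I$ of these characters is a $G_K$-set on which $P_K$ acts trivially. It therefore defines a tamely ramified \'etale $K$-algebra $E$ of degree $n$, and $\WD(V)=\Ind_E^K\chi$ for a smooth character $\chi$ of $E^\times$. The corresponding representation of $\GL_n(K)$ is supercuspidal exactly when $E$ is a field. If $n\neq p$ is prime, every supercuspidal representation that is not a twist of one of depth zero arises in this way.

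In place of a refinement we use a \emph{chamber} (Definition \ref{chamber}). It amounts to a Borel subgroup that contains the torus $E^\times$ but is defined only over the coefficient field. A chamber is \emph{non-critical} if it is in general position to the Hodge filtration. If $K/\Q_p$ is tamely ramified, every toral representation has a non-critical chamber. A tuple $k=(k_{\tau,j})$, indexed by $\tau:K\to L$ and $1\le j\le n$, is called \emph{dominant} if its entries are integers with $k_{\tau,1}>\dots>k_{\tau,n}$.

\begin{theo}\label{thmlocal}
Let $V_0$ be toral and let $w$ be a non-critical chamber. The framed deformation space contains a smooth locally closed subspace $\Lcal$ through $V_0$, of dimension $n^2+d\,\frac{n(n+1)}{2}$, and there is a continuous character $\delta:E^\times\to\Ocal(\Lcal)^\times$, with the following properties.\\
\noindent{\rm (i)} The weights of $\delta$ are the Sen weights of the family. They define a smooth map $\kappa:\Lcal\to\Abb^{nd}$.\\
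\noindent{\rm (ii)} If $\kappa(y)$ is dominant, then $V_y$ is toral with the same set $I$, and $\WD(V_y)=\Ind_E^K\chi_y$, where $\chi_y$ is the smooth part of $\delta_y$.\\
\noindent{\rm (iii)} If $E$ is a field, the $(\phi,\Gamma)$-module of $V_y$ is absolutely irreducible for every $y\in\Lcal$.
\end{theo}

Now let $F$ be a CM field such that the $p$-adic places of $F^+$ split in $F$. We call a $p$-adic representation of $G_F$ \emph{automorphic} if it is attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n(\Abb_F)$.

\begin{theo}\label{thmglobal}
Let $\rho$ be automorphic, with absolutely irreducible restriction to $G_{F(\mu_{p^\infty})}$. Let $S$ be a set of pairwise non-conjugate $p$-adic places of $F$ at which $\rho$ is toral and has a non-critical chamber. Let $k^0$ be the tuple of Hodge--Tate weights of $\rho$ at $S$. There are a closed polydisc $\Bfrak$ of dimension $n\sum_{v\in S}[F_v:\Q_p]$ centred at $k^0$ and a continuous representation $G_F\to\GL_n(\Ocal(\Bfrak))$ whose specializations $\rho_k$ satisfy the following.\\
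\noindent{\rm (i)} One has $\rho_{k^0}=\rho$, and $k$ is the tuple of Sen weights of $\rho_k$ at $S$.\\
\noindent{\rm (ii)} For every dominant $k\in\Bfrak$ the representation $\rho_k$ is automorphic.\\
\noindent{\rm (iii)} For such $k$, the representation $\rho_k$ is toral at $S$, with the same wild inertial types as $\rho$. The full inertial types agree if $k-k^0$ is sufficiently divisible.\\
\noindent{\rm (iv)} At the $p$-adic places outside $S\cup S^c$ all $\rho_k$ have the Hodge and inertial types of $\rho$. Away from $p$ they have the same restrictions to inertia as $\rho$.
\end{theo}

\begin{rem}
(i) The prime $p$, the rank and the residual representation are arbitrary. So is the Hodge filtration if the places in $S$ are tamely ramified over $p$. If $\rho$ is supercuspidal at some place, the irreducibility hypothesis only excludes self-twists by characters of $\Gal(F(\mu_{p^\infty})/F)$.\\
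(ii) The result is local on weight space. We do not estimate the radius of $\Bfrak$, and we do not glue the families to a global eigenvariety. The method does not reach supercuspidal representations of depth zero.
\end{rem}

\begin{cor}\label{cormodular}
Let $p$ be odd and let $f$ be a non-CM newform of weight $k_0\geq2$ and level $N$. Assume that its local component at $p$ is supercuspidal and is not a twist of a representation of depth zero. There are an integer $Q\geq1$ and analytic functions $a_\ell$, for primes $\ell\nmid N$, on a $p$-adic disc around $k_0$ with the following property. For every integer $k\geq2$ with $k\equiv k_0\bmod Q$, the values $a_\ell(k)$ are the Hecke eigenvalues of a newform of weight $k$ with the same level, character and inertial type at $p$ as $f$.
\end{cor}

The hypothesis holds, for example, if $f$ has trivial character and $\mathrm{ord}_pN\geq3$ is odd. All these forms and all their twists have infinite slope. So the rigidity in \cite{Con} does not persist if one asks only for analytic Hecke eigenvalues; see also Remark \ref{nottri}.

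We describe the proof. A $(\phi,\Gamma)$-module is an equivariant vector bundle on an annulus, and being de Rham is a condition at the zeros of $t$. Instead of a triangulation we ask only for stable flags on certain discs around these zeros. Wild inertia acts trivially on the de Rham cohomology of the discs. It follows that the existence of the flags amounts to finitely many equations, and that off the discs the bundle is canonically a sum of lines. This finiteness is in the spirit of Robba's index theorem \cite{Rob}. That large conductors allow interpolation without finite slope is known for $p$-adic $L$-functions from work of Rodrigues Jacinto \cite{RJ} and of Andreatta and Iovita \cite{AI}.

To prove automorphy we split the torus by a tame base change. The family need not become trianguline, because the chamber may order $I$ differently on different discs. But if only the weights belonging to one disc move, one obtains a family of finite slope for the ordering on that disc. Its radius is that of the fixed polydisc, however large the slope. We identify it with part of an eigenvariety, as in Hellmann's conjecture, and reach any dominant weight in finitely many steps, changing the refinement at each step. Changing refinements is the idea of the infinite fern \cite{GM} and of the ping-pong argument of Newton and Thorne \cite{NT2}. Partially classical eigenvarieties were used before by Ding \cite{Din} and Wu \cite{Wu}.

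\section{Preliminaries}

We enlarge $L$ whenever necessary. Points of rigid spaces are classical points. To \emph{shrink} a pointed affinoid is to replace it by a smaller affinoid neighbourhood of the base point. The cyclotomic character $\varepsilon$ has Sen weight $1$. A character $\delta$ of $K^\times$ has weights $\wt_\tau(\delta)$, with $\wt_\tau(\tau)=1$; these are the Sen weights of the rank one $(\phi,\Gamma)$-module $\mathcal R(\delta)$.

\subsection{$(\phi,\Gamma)$-modules as equivariant bundles}\label{secbundles}

Let $M\supset K$ be a finite Galois extension of $\Q_p$ and put $M_m=M(\mu_{p^m})$. After adjoining roots of unity to $M$, we assume that $M_\infty/M$ is totally and wildly ramified. Let $\Gcal=\Gal(M_\infty/K)$, and let $\Pcal$ be the image of $P_K$, an open normal subgroup of $\Gcal$.

The Robba ring of $M$ with coefficients in $L$ consists of the germs along $|T|=1$ of functions on
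\[\Acal=\{r_0\le|T|<1\}\quad\text{over } M^{\rm ur}\otimes_{\Q_p}L,\]
where $M^{\rm ur}$ is the maximal unramified subfield of $M$. This is a disjoint union of annuli, which $\phi$ permutes transitively. For $r_0$ close to $1$, a family $V$ of representations of $G_K$ over an affinoid $X$ gives a vector bundle $\Dcal$ on $X\times\Acal$ with commuting actions of $\phi$ and $\Gcal$ \cite{BCo}. By Galois descent such objects are the same as $(\phi,\Gamma)$-modules for $K$. We use the following facts from \cite{Ber,Fon}.
\begin{enumerate}
\item[(a)] The group $\Gal(M_\infty/\Q_p)$ preserves $|T|$, and $|\phi(T)|=|T|^p$. The form $dt$ vanishes nowhere, so $\phi$ is finite \'etale. The Lie algebra of $\Gcal$ acts through an operator $\nabla$, which is $t\,d/dt$ on functions.
\item[(b)] The zeros of $t$ are simple and lie on circles $|T|=r_m$ with $r_{m+1}^p=r_m$. If $L$ is large enough, the zeros on the $m$-th circle correspond equivariantly to the embeddings $\sigma:M_m\to L$, and $T(\sigma)=\sigma(\varpi_m)$ for a uniformizer $\varpi_m$ of $M_m$. Two of them lie on the same component if and only if they agree on $M^{\rm ur}$.
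\item[(c)] The completion $\hat\Dcal_\sigma$ at $\sigma$ is the $\sigma$-component of $D^+_{\rm dif}(V)$. The eigenvalues of $\nabla$ on $\hat\Dcal_\sigma/t$ are the Sen weights at $\tau=\sigma|_K$. Say that $V$ is \emph{de Rham at $\tau$} if $\hat\Dcal_\sigma[1/t]$ has a basis killed by $\nabla$. Over an Artinian base, $V$ is de Rham if and only if it is de Rham at every $\tau$.
\end{enumerate}

\begin{lem}\label{deRham}
Let $k_1>\dots>k_n$ be integers, let $\tau=\sigma|_K$, and let $B$ denote a finite local $L$-algebra.\\
\noindent{\rm (i)} Let $V$ be defined over $B$. Assume that $\hat\Dcal_\sigma$ has an increasing $\nabla$-stable full flag of direct summands such that $\nabla$ acts on $\gr_j/t$ by $k_j$. Then
\begin{equation}\label{split}
\hat\Dcal_\sigma\cong\bigoplus\nolimits_j t^{k_j}B[[t]],
\end{equation}
and in particular $V$ is de Rham at $\tau$.\\
\noindent{\rm (ii)} In a family over $X$, the $B$-valued points satisfying \eqref{split} are those of a closed subspace of $X$.
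\end{lem}
\begin{proof}
The operator $\nabla$ is bijective on $t^aB[[t]]$ for $a>0$. Hence $\gr_j\cong t^{k_j}B[[t]]$, and extensions of $\gr_j$ by $\gr_i$ split for $i<j$. This proves (i).

For (ii), let $h>k_1-k_n$. Impose that $\nabla$ has characteristic polynomial $\prod_j(Y-k_j)$ on $\hat\Dcal_\sigma/t$, and that $\prod_{i=k_n}^{k_1+h}(\nabla-i)$ kills $\hat\Dcal_\sigma/t^h$. These closed conditions follow from \eqref{split}. Conversely they give a basis of $\hat\Dcal_\sigma/t^h$ consisting of eigenvectors with eigenvalues $k_j$. It lifts to $\hat\Dcal_\sigma$, since $\nabla-k_j$ is bijective on $t^h\hat\Dcal_\sigma$.
\end{proof}

\begin{lem}\label{descent}
Let $\Dcal'\subset\Dcal$ be a coherent submodule defined near $|T|=1$, with $\phi^\ast\Dcal'=\Dcal'$. Assume that $\Dcal/\Dcal'$ is a successive extension of submodules of vector bundles. Then $\Dcal'$ extends uniquely to $X\times\Acal$ so that $\phi^\ast\Dcal'=\Dcal'$.
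\end{lem}
\begin{proof}
For $a\gg0$ the submodule is defined on the finite \'etale cover $\Acal'=\phi^{-a}(\Acal)$ of $\Acal$. Its two pullbacks to $\Acal'\times_\Acal\Acal'$ agree near $|T|=1$. This region meets every component, so the identity theorem and the hypothesis on the quotient show that they agree everywhere. Thus $\Dcal'$ descends.
\end{proof}

\subsection{The action of wild inertia}\label{secwild}

An element $g$ of the wild inertia group of $M_\infty/\Q_p$ acts on the field of norms by $T\mapsto T+O(T^2)$. So $g(T)/T-1$ is an overconvergent series with integral coefficients, whose coefficients in degrees $\le0$ are divisible by $p$. It has absolute value $<1$ on all circles close to $|T|=1$. The wild inertia group is topologically finitely generated. We may therefore fix a large $m$, a closed annulus
\[C=\{r^p\le|T|\le r\}\subset\Acal\quad\text{with } r^p<r_m<r,\]
and constants $c_0<c<1$ in $p^\Q$, such that for all such $g$
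\begin{equation}\label{near}
|g(T)-T|\le c_0|T|\quad\text{on } C.
\end{equation}

The set of zeros of $t$ on $C$ is $Z=\Hom(M_m,L)$. For $\sigma\in Z$ let $U$ be the closed disc $|T-T(\sigma)|\le c\,r_m$ in the component of $\sigma$. Let $U^\circ$ be the corresponding open disc and $\partial U=U\setminus U^\circ$. If two zeros differ by wild inertia, they define the same $U$ and $U^\circ$, by \eqref{near}. Otherwise they lie on different components or at distance $r_m$, and their discs are disjoint. We refer to these simply as \emph{the discs}, and put
\[W=C\setminus\bigcup\nolimits_UU^\circ.\]

The group $\Gcal$ permutes the discs with stabilizer $\Pcal$. To an orbit of discs we attach the set $J\subset\Hom(K,L)$ of restrictions $\sigma|_K$ of the zeros in it. We call $J$ a \emph{block}. The blocks partition $\Hom(K,L)$. If $U$ belongs to $J$, then $Z\cap U$ consists of $|J|$ free orbits under the image of $\Pcal$ in $\Gal(M_m/K)$.

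In the rest of this section $\Omega$ denotes $W$, a disc $U$, a circle $\partial U$, or one of the two boundary circles of $C$. With every point $x$, the affinoid $\Omega$ contains the open disc of radius $c|T(x)|$ around $x$. Hence $\Pcal$ preserves each component of $\Omega$.

\begin{lem}\label{homotopy}
The group $\Pcal$ acts trivially on $\Ocal(\Omega)\,dT/d\Ocal(\Omega)$.
\end{lem}
\begin{proof}
For $f\in\Ocal(\Omega)$, Cauchy's inequality gives $|f^{(i)}/i!|\le\|f\|\,(c|T|)^{-i}$ pointwise. By \eqref{near}, the series
\[h=\sum_{i\ge0}\frac{f^{(i)}}{i!}\cdot\frac{(g(T)-T)^{i+1}}{i+1}\]
converges in $\Ocal(\Omega)$ for $g\in\Pcal$. On each of the open discs just mentioned, $f\,dT$ has a primitive $\Phi$ and $h=g(\Phi)-\Phi$. Hence $dh=g(f\,dT)-f\,dT$.
\end{proof}

Let $\Delta\subset\Pcal$ be the finite kernel of $\log\varepsilon$, and let $\gamma\in\Pcal$ lift a generator of $\Pcal/\Delta\cong\Z_p$. For a Banach representation $N$ of $\Pcal$, the groups $H^0(\Pcal,N)$ and $H^1(\Pcal,N)$ are the kernel and cokernel of $\gamma-1$ on $N^\Delta$.

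\begin{prop}\label{index}
Let $\psi\neq1$ be a character of $\Pcal$ that is trivial on $\Gal(M_\infty/M)$. Let $\mathfrak d$ be a $\Pcal$-invariant divisor supported on $Z\cap\Omega$, and let $N=\Gamma(\Omega,\Ocal(\mathfrak d))\otimes\psi$. Then $H^0(\Pcal,N)=0$. The dimension of $H^1(\Pcal,N)$ is $|J|$ if $\Omega$ is a disc in the block $J$, and $0$ otherwise.
\end{prop}
\begin{proof}
First let $\mathfrak d=0$. The subgroup $\Gal(M_\infty/M)$ is open and central in $\Pcal$. An element $z\ne1$ of it that is close to $1$ acts on $\Ocal(\Omega)$ as $\exp(\log\varepsilon(z)\nabla)$. Then $z-1$ is $\nabla$ times an invertible operator commuting with $\Pcal$. Consequently $H^\ast(\Pcal,N)$ is the $\psi^{-1}$-eigenspace in the cohomology of
\[d:\Ocal(\Omega)\longrightarrow\Ocal(\Omega)\,dt/t,\]
on which $\Pcal$ acts through a finite quotient. The action on the kernel is trivial. The residue map exhibits the cokernel as an extension of $L^{Z\cap\Omega}$ by $\Ocal(\Omega)\,dT/d\Ocal(\Omega)$. By Lemma \ref{homotopy} only the residues contribute, and each orbit in $Z\cap\Omega$ contributes one dimension.

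Changing $\mathfrak d$ changes $N$ by finite-dimensional spaces, so it does not change the index of $\gamma-1$. Moreover $H^0$ remains zero, because restriction from $U$ to $\partial U$ is injective.
\end{proof}

\subsection{Deformations of stable flags}

\begin{prop}\label{ift}
Let $X$ be reduced and $x_0\in X(L)$. Let $\Fcal_0$ be a $\Pcal$-stable flag of subbundles of $\Dcal_{x_0}|_\Omega$, not necessarily full. Let $N$ be the quotient of $\End(\Dcal_{x_0}|_\Omega)$ by the endomorphisms preserving $\Fcal_0$. Assume that $H^0(\Pcal,N)=0$ and $\dim H^1(\Pcal,N)=s<\infty$.

After shrinking $X$, there are a map $\ob:X\to\Abb^s$ vanishing at $x_0$ and a $\Pcal$-stable flag $\Fcal$ over $\ob^{-1}(0)\times\Omega$ extending $\Fcal_0$, with the following uniqueness property. Let $f:\Zcal\to X$ be a map from a reduced affinoid, and let $z_0$ be a point with $\ob(f(z_0))=0$. If $\Fcal'$ is a $\Pcal$-stable flag over $\Zcal\times\Omega$ with $\Fcal'_{z_0}=\Fcal_{f(z_0)}$, then $\ob\circ f=0$ and $\Fcal'=f^\ast\Fcal$ near $z_0$.
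\end{prop}
\begin{proof}
Lift the identity of $\Dcal_{x_0}(\Omega)$ to a map $\Ocal(X)\hat\otimes\Dcal_{x_0}(\Omega)\to\Dcal(X\times\Omega)$ and average it over $\Delta$. After shrinking $X$ this is a $\Delta$-equivariant isomorphism. In these terms $\gamma$ acts as $(1+b)\gamma_0$, where $\gamma_0$ is its action at $x_0$. The endomorphism $b$ vanishes at $x_0$, so shrinking $X$ makes $\|b\|$ arbitrarily small.

Choose a $\Delta$-equivariant splitting of $\Fcal_0$. It identifies $N$ with the strictly block lower triangular endomorphisms. Flags close to $\Fcal_0$ are uniquely of the form $(1+u)\Fcal_0$, with $u$ a small family of elements of $N$. Such a flag is $\Delta$-stable if and only if $u$ takes values in $N^\Delta$. Since $\gamma$ normalizes $\Delta$, it then sends the flag to $(1+\Phi(u))\Fcal_0$, where $\Phi(u)$ again takes values in $N^\Delta$. Gaussian elimination gives
\[\Phi(u)-u=(\gamma_0-1)u+R(u).\]
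Here $\|R(0)\|=O(\|b\|)$, and on the ball $\|u\|\le\eta$ the map $R$ has Lipschitz constant $O(\max(\|b\|,\eta))$.

By hypothesis and the open mapping theorem, $N^\Delta=N_1\oplus N_2$, where $\dim N_2=s$ and $\gamma_0-1$ is a topological isomorphism from $N^\Delta$ onto $N_1$. Choose first $\eta$ and then $\|b\|$ small. By the contraction principle, the $N_1$-component of the equation $\Phi(u)=u$ has a unique solution $u\in\Ocal(X)\hat\otimes N^\Delta$ with $\|u\|\le\eta$. The same holds at each point of $X$. Let $\ob$ be the $N_2$-component of $R(u)$, and put $\Fcal=(1+u)\Fcal_0$.

At a point $x$, a stable flag with $\|u\|\le\eta$ thus exists only if $\ob(x)=0$, and it then equals $\Fcal_x$. The flags $\Fcal'_z$ satisfy this bound for $z$ near $z_0$, which proves the last assertion.
\end{proof}

\section{Construction of the local families}

Let $V_0$ be toral, with dominant Hodge--Tate weights $k^0$. Let $K'/K$ be the tame Galois extension cut out by the action of $G_K$ on $I$, and let $q$ be the cardinality of its residue field. We choose $M\supset K'$ so that $V_0$ is crystalline over $M$, and so that $M$ contains the maximal abelian extension of $K'$ of exponent $q-1$.

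The irreducible summands of $\WD(V_0)$ have disjoint restrictions to $P_K$, and none is isomorphic to its own Tate twist. Hence $\Hom(\WD(V_0),\WD(V_0)(1))=0$. It follows (see \cite[\S1.2]{All}) that the generic fibre of the framed deformation ring is smooth of dimension $n^2+dn^2$ at the point $x_0$ defined by $V_0$. It also follows that the de Rham tangent vectors form a subspace of dimension
\begin{equation}\label{dimg}
n^2+d\,\tfrac{n(n-1)}2.
\end{equation}
Let $X$ be a smooth affinoid neighbourhood of $x_0$. We apply Section 2 to the universal family on $X$.

\subsection{Chambers}

For an embedding $\sigma:\bar K\to\bar L$, the $\sigma$-component of $D_{\rm dR}(V_0)\otimes_K\bar K$ carries the Hodge flag. Through $D_{\rm pst}(V_0)$ it is also a sum of lines indexed by $I$.

\begin{defn}\label{chamber}
A \emph{chamber} assigns to every $\sigma$ a total order $w(\sigma)$ on $I$. We require that $w(\sigma g^{-1})=g\,w(\sigma)$ for $g\in G_K$, and that $w(\sigma)$ depends only on the restriction of $\sigma$ to the maximal tame extension of $\Q_p$. The chamber is \emph{non-critical} if, for every $\sigma$, the flag spanned by the lines in the order $w(\sigma)$ is opposite to the Hodge flag.
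\end{defn}

A chamber is thus a $\Gcal$-equivariant choice of an order on $I$ for each disc. It can be prescribed freely on one disc of each block. If $K/\Q_p$ is tame, every block has one element. A non-critical chamber then exists, because any basis of a vector space can be ordered so as to be opposite to a given flag.

Fix a non-critical chamber $w$. By Berger's comparison theorem \cite{Ber}, on each component of $\Acal$ we have
\begin{equation}\label{berger}
\Dcal_{x_0}[1/t]=\bigoplus\nolimits_{\psi\in I}\Ocal[1/t]\,e_\psi,\qquad\nabla e_\psi=0,\quad g\,e_\psi=\psi(g)e_\psi\quad(g\in\Pcal).
\end{equation}
Frobenius preserves the summands, and $\Gcal$ permutes them as it permutes $I$. Let $\psi_1<\dots<\psi_n$ be the order on a disc $U$. Intersecting the partial sums in \eqref{berger} with $\Dcal_{x_0}$ gives a $\Pcal$-stable full flag $\Fcal_0$ of subbundles on $U$. Its graded pieces have the form $\Ocal(\mathfrak d_j)\otimes\psi_j$. Non-criticality says that the $j$-th piece has Sen weight $k^0_{\tau,j}$ at each zero in $U$ above $\tau$.

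\subsection{The weight map}

Choose a disc $U$ in each block $J$. The module $N$ attached to $\Fcal_0$ is a successive extension of $n(n-1)/2$ modules as in Proposition \ref{index}, with characters $\psi_j\psi_i^{-1}$ for $i<j$. Proposition \ref{ift} therefore gives a map
\[\ob_J:X\longrightarrow\Abb^{|J|\,n(n-1)/2}\]
and a flag $\Fcal$ on $U$ over its zero locus. We transport $\Fcal$ by $\Gcal$ to the other discs of the block. For $\tau\in J$, let $\kappa_{\tau,j}$ be the function by which $\nabla$ acts on the fibre of $\gr_j\Fcal$ at a zero above $\tau$. It is defined on the zero locus of $\ob_J$, and we extend it to $X$ in any way. Put $\ob=(\ob_J)_J$ and $\kappa=(\kappa_{\tau,j})$, and define
\[\Lcal=\ob^{-1}(0)\subset X.\]

\begin{prop}\label{smooth}
A tangent vector at $x_0$ killed by $d\ob$ and $d\kappa$ is de Rham. After shrinking $X$, the space $\Lcal$ is smooth of dimension $n^2+d\,\frac{n(n+1)}2$ and $\kappa|_\Lcal$ is smooth. If $y\in\Lcal$ and $\kappa(y)$ is dominant, then $V_y$ is de Rham.
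\end{prop}
\begin{proof}
The first and last assertions follow from Lemma \ref{deRham}(i). The map $(\ob,\kappa)$ has $d\,n(n+1)/2$ components, and the kernel of its differential has dimension at most \eqref{dimg}. These two numbers add up to $\dim X$, so the differential is surjective.
\end{proof}

We call $y\in\Lcal$ dominant if $\kappa(y)$ is.

\subsection{The parameter}

On $W$ the function $t$ is invertible. Apply Proposition \ref{ift} to the line $\Ocal e_\psi$; by Proposition \ref{index} there is no obstruction. After shrinking $X$ we obtain a decomposition into $\Pcal$-stable line bundles
\[\Dcal|_{X\times W}=\bigoplus\nolimits_{\psi\in I}\Mcal_\psi.\]
After shrinking again, the following identities hold over $\Lcal$:
\begin{enumerate}
\item[(1)] $g\Mcal_\psi=\Mcal_{g\psi}$ for $g\in\Gcal$;
\item[(2)] $\phi^\ast\Mcal_\psi=\Mcal_\psi$ on the circle $|T|=r$;
\item[(3)] the $j$-th step of $\Fcal$ is $\Mcal_{\psi_1}\oplus\dots\oplus\Mcal_{\psi_j}$ on $\partial U$, in the order attached to $U$.
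\end{enumerate}
Indeed, each compares two $\Pcal$-stable flags that agree at $x_0$, so the uniqueness in Proposition \ref{ift} applies. Since $\Gcal/\Pcal$ is finite, there are only finitely many conditions.

By (3) we can glue $\Mcal_\psi$, along each $\partial U$, to the graded piece of $\Fcal$ labelled by $\psi$. This gives a line bundle $\Ncal_\psi$ on $\Lcal\times C$. By (2) its Frobenius pullbacks glue to a $\phi$-module near $|T|=1$. By (1) the group $\Gcal$ acts on $\bigoplus_\psi\Ncal_\psi$.

Let $E_\psi\subset K'$ be the fixed field of the stabilizer of $\psi$. Then $\Ncal_\psi$ is a family of $(\phi,\Gamma)$-modules of rank one for $E_\psi$. By \cite[Theorem 6.2.14]{KPX} it is $\mathcal R(\delta_\psi)$, up to a line bundle on $\Lcal$, for a character $\delta_\psi:E_\psi^\times\to\Ocal(\Lcal)^\times$. Letting $\psi$ run through representatives of the orbits in $I$, we obtain the character $\delta$ of $E^\times$. By construction its weights are the $\kappa_{\tau,j}$, and the smooth part of $\delta_{x_0}$ is $\chi$.

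For dominant $y$, the character $\delta_y$ is the product of an algebraic character and a smooth character $\chi_y=(\chi_{\psi,y})$. Shrink $X$ so that $\delta_y/\delta_{x_0}\equiv1\bmod p^2$ on $\Ocal_E^\times$, and so that $\kappa(y)\equiv k^0$ modulo a high power of $p$. On the principal units, $\chi_y/\chi$ then has finite order and is congruent to $1$ modulo $p^2$, so it is trivial there. It is trivial on all units if moreover $\kappa(y)\equiv k^0\bmod q-1$.

\begin{prop}\label{type}
Let $y\in\Lcal$ be dominant. The decomposition over $W$ extends to an isomorphism $\Dcal_y[1/t]\cong\bigoplus_\psi\Ncal_{\psi,y}[1/t]$ compatible with $\phi$ and $\Gcal$. On each disc, $\Fcal_y[1/t]$ is the flag of partial sums. In particular $\WD(V_y)=\Ind_E^K\chi_y$.
\end{prop}
\begin{proof}
Fix a disc $U$, with order $\psi_1<\dots<\psi_n$. The character $\chi_y/\chi$ is tame, so it becomes unramified over $M$. Hence $\gr_j\Fcal_y[1/t]$ has a generator killed by $\nabla$, on which $\Pcal$ acts through $\psi_j$. We show by induction that it has a lift $e_j$ with the same two properties.

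For any lift $e$, write $\nabla e=\sum_{i<j}f_ie_i$ with $f_i\in\Ocal(U)[1/t]$. For $g\in\Pcal$, the element $\psi_j(g)^{-1}ge$ is another lift. So the class of $f_i\,dt/t$ modulo $d(\Ocal(U)[1/t])$ lies in the eigenspace of $\psi_j\psi_i^{-1}\ne1$. The form has no residues, since $V_y$ is de Rham. Its class is therefore that of a holomorphic form, and is $\Pcal$-invariant by Lemma \ref{homotopy}. Thus the class vanishes, and we can choose $e$ with $\nabla e=0$. Now $\Pcal$ acts through a finite quotient on the $L$-span of $e_1,\dots,e_{j-1},e$. We let $e_j$ be the $\psi_j$-component of $e$.

On $\partial U$ we have $\Mcal_{\psi_i,y}\cong\Ocal\otimes\psi_i$. By Proposition \ref{index}, the component of $e_j$ in $\Mcal_{\psi_i,y}$ is zero for $i\neq j$. So the decomposition over $W$ extends meromorphically over each disc, and then by $\phi$ to the boundary of $\Acal$. It is compatible with $\phi$ and $\Gcal$, because it is so over $W$.
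\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlocal}]
Only (iii) remains. A saturated $(\phi,\Gamma)$-submodule of $\Dcal_y$ is defined over $C$ by Lemma \ref{descent}. On a component of $W$ the equivariant line bundles $\Mcal_{\psi,y}$ are simple, because $\nabla$ has no zeros there. They are pairwise non-isomorphic, since the graphs of small homomorphisms would contradict the uniqueness in Proposition \ref{ift}. So on each component the submodule is a sum of some of the $\Mcal_{\psi,y}$. By (2), the resulting subset of $I$ is the same on all components, and by (1) it is $\Gcal$-stable. If $E$ is a field, it is empty or all of $I$. The argument holds after any extension of scalars.
\end{proof}

\subsection{Comparison with trianguline families}

In this subsection we assume $K'=K$. Then all discs in a block $J$ carry the same order $\psi_1<\dots<\psi_n$, and we write $\chi_{j,y}=\chi_{\psi_j,y}$. The triangulation of $\Dcal_y$ defined by this order may be critical at embeddings outside $J$. The following proposition allows this.

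\begin{prop}\label{limit}
Let $\Zcal$ be an irreducible reduced affinoid with a map to $X$, and let $z_0\in\Zcal$ map to a dominant point $y\in\Lcal$. Let $\theta_1,\dots,\theta_n:K^\times\to\Ocal(\Zcal)^\times$ be characters such that each $\theta_{j,z_0}/\chi_{j,y}$ is algebraic. Assume that $\Dcal_z$ is strictly trianguline with parameter $\theta_z$, in the sense of \cite{KPX}, for a Zariski dense set of $z\in\Zcal$. Then:\\
\noindent{\rm (i)} $\wt_\tau(\theta_{j,z_0})=\kappa_{\tau,j}(y)$ for all $\tau\in J$ and all $j$.\\
\noindent{\rm (ii)} The map $\ob_J$ vanishes on $\Zcal$.
\end{prop}
\begin{proof}
By \cite[Corollary 6.3.10]{KPX} there is a proper birational map $\Zcal'\to\Zcal$, with $\Zcal'$ reduced, such that the pullback of $\Dcal$ has a filtration $\Fil_\bullet$ by coherent $(\phi,\Gamma)$-submodules with the following property. Locally on $\Zcal'$, its $j$-th graded piece embeds in $\mathcal R(\theta_j)$, with cokernel killed by a power of $t$. By Lemma \ref{descent} the filtration is defined over $C$.

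Choose $z'\in\Zcal'$ above $z_0$. After inverting $t$, the filtration consists of subbundles. Its fibre at $z'$ has graded pieces $\mathcal R(\chi_{j,y})[1/t]$, between which there are no non-zero maps. By Proposition \ref{type}, this fibre is the flag of partial sums, and it equals $\Fcal_y[1/t]$ on a disc $U$ of the block $J$.

Let $U'=\phi^{-a}(U)$, with $a$ so large that the above embeddings are defined over $U'$ near $z'$. We denote the pullback of $\Fcal_y$ to $U'$ by the same letter. We prove by descending induction on $j$ that $\Fil_j$ is a subbundle over $U'$ near $z'$, and that (i) holds for the indices larger than $j$. Assume this for $j$. The map $\Fil_j\to\mathcal R(\theta_j)$ induces at $z'$ a map
\[\gr_j\Fcal_y\longrightarrow\mathcal R(\theta_{j,z_0})\quad\text{on } U',\]
which is an isomorphism away from $t=0$. It commutes with $\nabla$, so its order of vanishing at a zero above $\tau\in J$ is $\kappa_{\tau,j}(y)-\wt_\tau(\theta_{j,z_0})$. This number is therefore non-negative.

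On the other hand, the $\wt_\tau(\theta_i)$ are the roots of the Sen polynomial on a dense subset of $\Zcal$, hence at $z_0$. By the induction hypothesis, $\wt_\tau(\theta_{j,z_0})$ is one of the integers $\kappa_{\tau,1}(y)>\dots>\kappa_{\tau,j}(y)$. It must be the last one. So $\Fil_j\to\mathcal R(\theta_j)$ is surjective over $U'$ at $z'$, hence near $z'$, and its kernel $\Fil_{j-1}$ is a subbundle. This completes the induction and proves (i).

Since $U'\to U$ is faithfully flat, $\Fil_\bullet$ is near $z'$ a $\Pcal$-stable flag of subbundles over $U$, with fibre $\Fcal_y$ at $z'$. By Proposition \ref{ift}, $\ob_J$ vanishes near $z'$. As $\Zcal'$ is irreducible and reduced, $\ob_J$ vanishes on $\Zcal'$, and hence on $\Zcal$.
\end{proof}

\section{The global construction}

We keep the notation of Theorem \ref{thmglobal}. Let $\Sigma$ be a finite set of places of $F^+$ containing the $p$-adic places and those at which $F$ or $\rho$ ramifies.

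\subsection{The family of Galois representations}

Let $\Xfrak$ be the rigid space of conjugate self-dual pseudodeformations of the reduction of $\rho$ that are unramified outside $\Sigma$; see \cite[\S2]{NT1}. A small affinoid neighbourhood $\Vfrak$ of $\rho$ carries a family of representations, all absolutely irreducible on $G_{F(\mu_{p^\infty})}$. The tangent space at $\rho'\in\Vfrak$ is $H^1(G_{F^+,\Sigma},\ad\rho')$, and the obstructions lie in $H^2$. Since $\rho$ is odd \cite{BC}, the Euler characteristic formula shows that $\Xfrak$ has dimension at least
\[g=[F^+:\Q]\,\tfrac{n(n+1)}2\]
at $\rho$. We use Thorne's theorem in the following form.

\begin{theo}[{\cite{Tho}}]\label{selmer}
Let $\rho'$ be automorphic and absolutely irreducible on $G_{F(\mu_{p^\infty})}$. A class in $H^1(G_{F^+,\Sigma},\ad\rho')$ that is de Rham at all $p$-adic places is zero.
\end{theo}

The theorem is stated in loc.\ cit.\ for $H^1_f$. The two forms agree, because the local Weil--Deligne representations of $\rho'$ are generic by local-global compatibility \cite{Car}; see \cite[\S1]{All}.

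Complete $S$ to a set $\tilde S$ containing one place above each $p$-adic place of $F^+$. A basis of the family maps $\Vfrak$ to the local framed deformation spaces. For $v\in S$ we pull back the functions $\ob$ and $\kappa$ of Section 3. For $v\in\tilde S\setminus S$, the local space is smooth at $\rho|_{G_{F_v}}$. So is its potentially semistable locus of the given Hodge and inertial type, which has codimension $[F_v:\Q_p]\,n(n+1)/2$ \cite{Kis2,All}. We pull back that number of local equations for it.

Together these functions give a map $\Vfrak\to\Abb^g$. Its differential at $\rho$ is injective, by Proposition \ref{smooth} and Theorem \ref{selmer}. Since the dimension at $\rho$ is at least $g$, the map is a local isomorphism. Consider the locus on which all the functions other than $\kappa$ vanish. After shrinking, $\kappa$ identifies it with a polydisc, and we obtain a closed subspace
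\[\Bfrak\subset\Vfrak.\]

This family has properties (i) and (iii) of Theorem \ref{thmglobal}, and property (iv) at $p$. At a place not dividing $p$, the representation $\rho$ is a smooth point of the local lifting space. So nearby points have the same restriction to inertia \cite[Lemmas 1.3.2 and 1.3.4]{BLGGT}. It remains to prove (ii).

\subsection{Comparison with eigenvarieties}\label{seceigen}

In this subsection we make the following assumption.
\begin{enumerate}
\item[$(\ast)$] The degree $[F^+:\Q]$ is even, all places in $\Sigma$ split in $F$, and $K'=F_v$ for every $v\in S$.
\end{enumerate}
There is then a definite unitary group $G$ in $n$ variables for $F/F^+$ that is quasi-split at all finite places. By \cite{Lab}, a point of $\Vfrak$ is automorphic if and only if it is attached to an automorphic representation of $G$ that is spherical outside $\Sigma$.

Fix $v\in S$, and put $K=F_v$, with uniformizer $\varpi$. Fix a level away from $v$, hyperspecial outside $\Sigma$, and algebraic weights at the other $p$-adic places. We recall the standard properties of overconvergent forms on $G$ at $v$; see \cite{Buz,Che,Loe}, and \cite{Jon,BHS2} for (E2).
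\begin{enumerate}
\item[(E1)] A weight is an $n$-tuple $\eta$ of characters of $\Ocal_K^\times$. A finite slope eigenform of weight $\eta$ has a Galois pseudorepresentation $\rho'$. It also has a parameter $\theta$, an $n$-tuple of characters of $K^\times$ extending $\eta$. We normalize these so that a classical eigenform has $\theta_j=\chi_j\prod_\tau\tau^{k_{\tau,j}}$, where $k$ is the dominant tuple of Hodge--Tate weights and the $\chi_j$ are the characters of $\WD(\rho'|_{G_K})$ in some order. For an irreducible principal series every order occurs. One always has
\begin{equation}\label{slope}
|\theta_1\cdots\theta_j(\varpi)|\le1\qquad(1\le j\le n).
\end{equation}
\item[(E2)] If $a=\wt_\tau(\eta_j)-\wt_\tau(\eta_{j+1})$ is a positive integer, there is a BGG operator $\Theta_{\tau,j}$ on forms of weight $\eta$. It preserves $\rho'$ and replaces $(\theta_j,\theta_{j+1})$ by $(\theta_j\tau^{-a},\theta_{j+1}\tau^a)$. If $\eta$ is locally algebraic and dominant, a form killed by all $\Theta_{\tau,j}$ is classical.
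\end{enumerate}

We also need a partial version. Let $J\subset\Hom(K,L)$, and let $\eta$ be a family of weights over an affinoid $Y$. Assume that the $\tau$-weights of $\eta$ are constant and dominant for $\tau\notin J$, and that the remaining ones identify $Y$ with a polydisc in $\Abb^{n|J|}$. Call a form \emph{$J$-analytic} if it is killed by the $\Theta_{\tau,j}$ with $\tau\notin J$.

Such forms take values in the tensor product of a fixed algebraic representation with an induced representation whose elements are locally power series in the embeddings $\tau\in J$ alone. For a fixed radius of analyticity this coefficient module is orthonormalizable over $\Ocal(Y)$, its formation commutes with base change, and the strictly dominant Hecke operator is compact on the forms. The eigenvariety machine \cite{Buz} therefore gives a reduced space $\Ecal_J\to Y$, whose points are the eigensystems $(\rho',\theta)$ of $J$-analytic forms of finite slope. We keep only its part lying over $\Xfrak$. It has two properties that we use.
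\begin{enumerate}
\item[(E3)] It is finite over a Fredholm hypersurface. So its image in $Y\times\Xfrak\times\mathbb G_m^n$, with last coordinates $\theta_j(\varpi)$, is Zariski closed.
\item[(E4)] Every point has arbitrarily small affinoid neighbourhoods whose irreducible components are finite and surjective over a polydisc in $Y$.
\end{enumerate}
For $J=\Hom(K,L)$ this is a piece of the usual eigenvariety at $v$.

\begin{lem}\label{dense}
Let $z_0\in\Ecal_J$ lie over $\Vfrak$. Assume that its weight is locally algebraic, with smooth parts that are pairwise distinct on the principal units. Let $\Zcal$ be a component through $z_0$ of a small neighbourhood as in {\rm (E4)}. Then $\Zcal$ contains a Zariski dense set of classical points $z$ at which $\rho_z|_{G_K}$ is strictly trianguline. The parameter is obtained from $\theta_z$ by a fixed permutation of the $\tau$-weights for each $\tau\notin J$.
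\end{lem}
\begin{proof}
The points of dominant weight $k$, with all gaps $k_{\tau,j}-k_{\tau,j+1}$ for $\tau\in J$ larger than a given constant, are Zariski dense in $\Zcal$. The valuations of the units $\theta_j(\varpi)$ are bounded on $\Zcal$. If the gaps are large, \eqref{slope} forces the $\Theta_{\tau,j}$ with $\tau\in J$ to kill the eigenform. So these points are classical.

At such a point the characters $\chi_j$ are still distinct on the principal units. So $\rho_z|_{G_K}$ is potentially crystalline, and their order defines a strict triangulation. Its parameter $\theta'$ arises from $\theta_z$ by permuting the weights at each $\tau$. Thus
\[\theta'_1\cdots\theta'_j=\theta_{1,z}\cdots\theta_{j,z}\prod\nolimits_\tau\tau^{-a_\tau},\qquad a_\tau\geq0.\]
If the permutation at $\tau$ does not preserve $\{1,\dots,j\}$, then $a_\tau$ is at least the smallest gap at $\tau$. As the $(\phi,\Gamma)$-module is \'etale, $\theta'$ also satisfies \eqref{slope}. Hence the permutations at $\tau\in J$ are trivial when the gaps are large. There are finitely many choices for the other permutations, and one of them occurs on a Zariski dense set.
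\end{proof}

\begin{prop}\label{step}
Let $y_0\in\Bfrak$ be dominant and automorphic, and let $J$ be a block at a place $v\in S$. Let $Y\subset\Bfrak$ be the polydisc on which all weights outside $J$ equal those of $y_0$. Then every dominant point of $Y$ is automorphic.
\end{prop}
\begin{proof}
Let $\psi_1<\dots<\psi_n$ be the order attached to $J$. Define characters $K^\times\to\Ocal(Y)^\times$ by
\[\vartheta_j=\delta_{\psi_j}\prod_{\tau\notin J}\tau^{\,\kappa_{\tau,j}-\wt_\tau(\delta_{\psi_j})}.\]
The exponents are constant integers on $Y$. At a dominant point $y$ we have $\vartheta_{j,y}=\chi_{j,y}\prod_\tau\tau^{\kappa_{\tau,j}(y)}$. Form $\Ecal_J\to Y$ for the weight $\vartheta|_{\Ocal_K^\times}$, with the level and the weights away from $v$ given by $y_0$. By (E1) it contains the point $z_0=(\rho_{y_0},\vartheta_{y_0})$. Choose $\Zcal$ through $z_0$ as in Lemma \ref{dense}, small enough to map to $\Vfrak$.

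\emph{Step 1: the map $\Zcal\to\Vfrak$ factors through $Y$.} Let $Y^+\subset\Vfrak$ be the closed subspace defined by $\ob_J=0$ and by the conditions \eqref{split}, with the weights of $y_0$, at all embeddings outside $J$ of all places in $\tilde S$. It contains $Y$. A tangent vector to $Y^+$ at $y_0$ that is killed by the $d\kappa_{\tau,j}$ with $\tau\in J$ is de Rham at every embedding, by Lemma \ref{deRham}. By Theorem \ref{selmer} it vanishes. So the tangent space has dimension at most $n|J|=\dim Y$, and $Y^+=Y$ near $y_0$.

The conditions \eqref{split} hold at the classical points of $\Zcal$, hence on $\Zcal$. The fixed permutations in Lemma \ref{dense} multiply $\theta$ by a constant algebraic character. Proposition \ref{limit}(ii), applied to the resulting parameter, shows that $\ob_J$ vanishes on $\Zcal$. Thus $\Zcal$ maps to $Y^+$. Being irreducible, it maps to $Y$.

\emph{Step 2: $(\rho_y,\vartheta_y)$ lies on $\Ecal_J$ for every $y\in Y$.} Let $z\in\Zcal$ be one of the classical points above, lying over $y\in Y$. By Step 1, $\rho_z=\rho_{y'}$ for some $y'\in Y$ with the same sets of Sen weights as $y$. We may assume from the start that the discs in which $\kappa_{\tau,1},\dots,\kappa_{\tau,n}$ vary on $\Bfrak$ are disjoint. Then $y'=y$.

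The smooth parts of $\theta_z$ and of $\vartheta_y$ are both orderings of the characters of $\WD(\rho_y|_{G_K})$, by (E1) and Proposition \ref{type}. They agree on units, so $\theta_z=\vartheta_y$. The claim therefore holds on a Zariski dense subset of $Y$. By (E3) it holds on all of $Y$.

\emph{Step 3: classicality.} Let $y\in Y$ be dominant, and let $f$ be a $J$-analytic eigenform with eigensystem $(\rho_y,\vartheta_y)$. Suppose that $f$ is not classical. By (E2), $\Theta_{\tau,j}f\neq0$ for some $j$ and some $\tau\in J$. This gives a point $(\rho_y,\theta)$ of the usual eigenvariety, with the smooth parts $\chi_{1,y},\dots,\chi_{n,y}$ and with $\wt_\tau(\theta_j)=\kappa_{\tau,j+1}(y)$. Apply Lemma \ref{dense} at this point to the set of all embeddings. It provides a family as in Proposition \ref{limit}, and part (i) of that proposition gives $\wt_\tau(\theta_j)=\kappa_{\tau,j}(y)$. This is a contradiction. So $f$ is classical and $\rho_y$ is automorphic.
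\end{proof}

\subsection{Base change}

\begin{proof}[Proof of Theorem \ref{thmglobal}{\rm (ii)}]
Assume first $(\ast)$, and let $k\in\Bfrak$ be dominant. Replace the coordinates of $k^0$ by those of $k$, one block at a time. All intermediate points are dominant and lie in the polydisc $\Bfrak$. By Proposition \ref{step} they are all automorphic.

In general, choose a solvable totally real Galois extension $F_1^+/F^+$ of even degree with the following properties \cite[Lemma 4.1.2]{CHT}. The places above $\Sigma$ split in $F_1=FF_1^+$. The completions of $F_1$ above $v\in S$ are isomorphic to the field $K'$ attached to $v$. The groups $G_{F_1}$ and $G_F$ have the same image under $\rho\oplus\varepsilon$. The last property only requires linear disjointness from one finite extension, since a compact $p$-adic Lie group has open Frattini subgroup.

Then $\rho|_{G_{F_1}}$ satisfies $(\ast)$ and the hypotheses of the theorem, for the places above $S$ and the same chambers. Let $\Bfrak_1$ be its family. We make the same choices of $M$, $C$ and $c$ for $F_v$ and for $K'$. As $K'/F_v$ is tame, the discs and the group $\Pcal$ are the same for both fields. So the flags on $\Bfrak$ are also stable flags for the family restricted to $G_{F_1}$. By the uniqueness in Proposition \ref{ift}, the restricted family satisfies the equations $\ob=0$ for $F_1$ near $k^0$. It also satisfies the conditions at the other $p$-adic places.

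After shrinking $\Bfrak$, restriction therefore defines a map $\Bfrak\to\Bfrak_1$, and this map preserves dominance. So $\rho_k|_{G_{F_1}}$ is irreducible and automorphic for dominant $k$. By solvable descent \cite[Lemma 2.2.2]{BLGGT}, $\rho_k$ is automorphic.
\end{proof}

\subsection{The $2$-dimensional case}

\begin{proof}[Proof of Corollary \ref{cormodular}]
Let $\rho_f$ be the representation attached to $f$, with Sen weights $(k_0-1,0)$. As $p$ is odd, its Weil--Deligne representation at $p$ restricts to a sum of two characters of wild inertia. If they were equal, a twist of the representation would be tame. So $\rho_f$ is toral at $p$, and it has a non-critical chamber.

Choose an imaginary quadratic field $F$ in which $p$ splits, and an algebraic character $\xi$ of $G_F$ such that $\rho=\rho_f|_{G_F}\otimes\xi$ is conjugate self-dual \cite[Lemma A.2.5]{BLGGT}. Since $f$ has no CM, the Zariski closure of the image of $\rho_f$ contains $\mathrm{SL}_2$. So $\rho$ is absolutely irreducible on $G_{F(\mu_{p^\infty})}$. Theorem \ref{thmglobal} gives a two-dimensional family $\Bfrak\subset\Vfrak$, cut out by the single equation $\ob=0$.

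Consider the deformations of $\rho_f$ with fixed determinant that are unramified outside $N$. As $\rho_f$ is odd, they form a space of dimension at least $2$ at $\rho_f$. Restriction and twisting map a neighbourhood of $\rho_f$ to $\Vfrak$, injectively on tangent spaces. The locus $\ob=0$ has dimension at least $1$, and it maps to the line in $\Bfrak$ on which $\kappa_1+\kappa_2$ is constant. It is therefore locally isomorphic to this line.

We obtain a family $\rho_s$ of representations of $G_\Q$, over a disc around $s=0$, with Sen weights $(k_0-1+s,-s)$. Let $s$ be an integer in the disc with $k_0+2s\geq2$. By Theorem \ref{thmglobal} and quadratic descent, $\rho_s\otimes\varepsilon^s$ is attached to a newform of weight $k_0+2s$. On a small disc, $\varepsilon^s$ agrees with the analytic family $\exp(s\log\varepsilon)$ for $s$ divisible by $p-1$. Let $a_\ell$ be the trace of Frobenius at $\ell$ on $\rho_s\otimes\exp(s\log\varepsilon)$. If $s$ is divisible by $p^2-1$ and by a large power of $p$, all inertial types are those of $f$, and hence so are the level and the character.
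\end{proof}

\begin{rem}\label{nottri}
By \cite{BCh}, a potentially trianguline representation of $G_{\Q_p}$ of dimension $2$ is trianguline, induced, or a twist of a de Rham representation. Assume that $\rho_f|_{G_{\Q_p}}$ is not induced; this is an open condition. By Theorem \ref{thmlocal}(iii), the nearby members of non-integral weight are then not potentially trianguline. So no base change puts the family on an eigenvariety.
\end{rem}

\begin{thebibliography}{BLGGT}
\bibitem[All]{All} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem[AI]{AI} F. Andreatta, A. Iovita, \emph{Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field}, Comment. Math. Helv. 99 (2024).
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
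\bibitem[BC]{BC} J. Bella\"iche, G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem[Ber]{Ber} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
\bibitem[BCh]{BCh} L. Berger, G. Chenevier, \emph{Repr\'esentations potentiellement triangulines de dimension $2$}, J. Th\'eor. Nombres Bordeaux 22 (2010).
\bibitem[BCo]{BCo} L. Berger, P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem[BHS1]{BHS1} C. Breuil, E. Hellmann, B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
\bibitem[BHS2]{BHS2} C. Breuil, E. Hellmann, B. Schraen, \emph{Smoothness and classicality on eigenvarieties}, Invent. Math. 209 (2017).
\bibitem[Buz]{Buz} K. Buzzard, \emph{Eigenvarieties}, in: $L$-functions and Galois representations, Cambridge, 2007.
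\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem[Che]{Che} G. Chenevier, \emph{Une application des vari\'et\'es de Hecke des groupes unitaires}, in: Shimura varieties, Cambridge, 2020.
\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[CS]{CS} R. Coleman, W. Stein, \emph{Approximation of eigenforms of infinite slope by eigenforms of finite slope}, in: Geometric aspects of Dwork theory, de Gruyter, 2004.
\bibitem[Con]{Con} A. Conti, \emph{$p$-adic rigidity of eigenforms of infinite slope}, arXiv:2403.16918.
\bibitem[Din]{Din} Y. Ding, \emph{Formes modulaires $p$-adiques sur les courbes de Shimura unitaires et compatibilit\'e local-global}, M\'em. Soc. Math. Fr. 155 (2017).
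\bibitem[EP]{EP} M. Emerton, V. Pa\v{s}k\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, arXiv:1809.06598.
\bibitem[Fon]{Fon} J.-M. Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque 295 (2004).
\bibitem[GM]{GM} F. Gouv\^ea, B. Mazur, \emph{On the density of modular representations}, in: Computational perspectives on number theory, Amer. Math. Soc., 1998.
\bibitem[Hel]{Hel} E. Hellmann, \emph{Families of trianguline representations and finite slope spaces}, arXiv:1202.4408.
\bibitem[Jon]{Jon} O. Jones, \emph{An analogue of the BGG resolution for locally analytic principal series}, J. Number Theory 131 (2011).
\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\phi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Kis1]{Kis1} M. Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).
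\bibitem[Kis2]{Kis2} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in: On the stabilization of the trace formula, International Press, 2011.
\bibitem[Liu]{Liu} R. Liu, \emph{Triangulation of refined families}, Comment. Math. Helv. 90 (2015).
\bibitem[Loe]{Loe} D. Loeffler, \emph{Overconvergent algebraic automorphic forms}, Proc. London Math. Soc. 102 (2011).
\bibitem[NT1]{NT1} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[NT2]{NT2} J. Newton, J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).
\bibitem[Rob]{Rob} P. Robba, \emph{On the index of $p$-adic differential operators I}, Ann. of Math. 101 (1975).
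\bibitem[RJ]{RJ} J. Rodrigues Jacinto, \emph{$(\phi,\Gamma)$-modules de de Rham et fonctions $L$ $p$-adiques}, arXiv:1702.05636.
\bibitem[Tho]{Tho} J. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.
\bibitem[Wu]{Wu} Z. Wu, \emph{Local models for the trianguline variety and partially classical families}, arXiv:2103.03823.
\end{thebibliography}

\end{document}
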